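\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\send}{s_{\mathrm{end}}}
\DeclareMathOperator{\Diag}{Diag}

\title{Distributed Maximum Flow and Minimum-Cost Flow:\\ Exact Solutions in Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an $n$-node network of hop-diameter $D$ whose links carry directed arcs with polynomially bounded capacities and costs, the distributed Minimum-Cost Flow problem asks the nodes to compute an optimal flow by exchanging $O(\log n)$-bit messages (the CONGEST model). Ghaffari et al.\ [PODC '15] showed that undirected maximum flow can be \emph{approximated} in $n^{o(1)}(\sqrt n+D)$ rounds. For \emph{exact} flows, the bound of de Vos [SIROCCO '23] is $n^{1/2+o(1)}(\sqrt n+D)$, which is at least linear even if $D$ is constant. We break this linear barrier with the following results:
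\begin{itemize}
\item A randomized algorithm computes an exact minimum-cost flow, and hence an exact maximum flow, in $n^{9/10+o(1)}+Dn^{2/5+o(1)}$ rounds. This saves a factor $n^{1/10-o(1)}$ for every $D$, and it is sublinear for $D\le n^{3/5-\varepsilon}$ at every edge density.
\item A maximum-weight matching in a bipartite network can be computed within the same bound.
\end{itemize}
The algorithm is an interior point method whose use of congestion resembles that of Probst Gutenberg and Wulff-Nilsen [SODA '20] in dynamic shortest paths. Slowing down the few congested arcs keeps the result of one network-wide computation useful for polynomially many steps.
\end{abstract}

\section{Introduction}

Maximum Flow and Minimum-Cost Flow are central problems of network optimization, and they contain shortest paths and bipartite matching as special cases. In a distributed network, the first milestone for such a global problem is to solve it in fewer rounds than there are nodes, provided that the diameter is small. For exact shortest paths this was achieved by Elkin~\cite{Elk17}. For exact flows it has, to our knowledge, remained open.

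\paragraph{The problem.} The network is a connected simple graph $G=(V,E)$ with $n$ nodes and hop-diameter $D$. In each synchronous round, each link transmits $O(\log n)$ bits in both directions. Each link carries $O(1)$ directed arcs, known to its endpoints. An arc $e$ has a positive integer capacity $u_e$ and an integer cost $q_e$, and a node $v$ has an integer demand $b_v$. All these numbers are at most $n^{O(1)}$ in absolute value. We want an integral flow of minimum cost that respects the capacities and has net inflow $b_v$ at each $v$, or the answer that no feasible flow exists. The endpoints of each arc must learn its flow. Maximum Flow reduces to this problem by binary search on the flow value.

\paragraph{Related Work.} Collecting the input at one node takes $O(|E|)$ rounds, and $\tilde\Omega(\sqrt n+D)$ rounds are necessary~\cite{DHK12}. Ghaffari, Karrenbauer, Kuhn, Lenzen and Patt-Shamir~\cite{GKK15} almost matched this lower bound for $(1+\varepsilon)$-approximate maximum flow in undirected graphs. Forster, Goranci, Liu, Peng, Sun and Ye~\cite{FGL21} solved Laplacian systems in $n^{o(1)}(\sqrt n+D)$ rounds. From this they obtained exact \emph{unit-capacity} flows in $|E|^{3/7+o(1)}(\sqrt nD^{1/4}+D)$ rounds, which is sublinear only for quite sparse graphs.

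For general capacities, de Vos~\cite{Vos23} ran the interior point method of Lee and Sidford~\cite{LS14} on top of this solver and obtained $n^{1/2+o(1)}(\sqrt n+D)$ rounds. Each factor of this product is a known barrier. A general-purpose interior point method is not known to need polynomially fewer than $\sqrt n$ steps, and one network-wide Laplacian solve needs $\tilde\Omega(\sqrt n+D)$ rounds~\cite{FGL21}.

Faster algorithms exist for planar networks; see~\cite{Sen26} and its references. A maximum-cardinality matching of size $\mu$ can be found in $\Ot(\mu)$ rounds~\cite{AKO18,IKY24}, which is again linear when the matching is large.

\paragraph{Our results.} We show that the two barriers do not have to be multiplied.

\begin{theorem}\label{thm:main}
There is a randomized CONGEST algorithm that w.h.p.\ solves Minimum-Cost Flow exactly in $n^{9/10+o(1)}+Dn^{2/5+o(1)}$ rounds. The same bound holds for Maximum Flow.
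\end{theorem}

The bound does not depend on the number of links, so it also gives a sublinear algorithm for matchings in dense networks of small diameter.

\begin{theorem}\label{thm:matching}
In a bipartite network with polynomially bounded integer weights, a maximum-weight matching can be computed w.h.p.\ in $n^{9/10+o(1)}+Dn^{2/5+o(1)}$ CONGEST rounds.
\end{theorem}

\paragraph{Our Techniques.} Our approach resembles the way Probst Gutenberg and Wulff-Nilsen~\cite{PW20} make precomputed shortest paths survive many vertex deletions. They give each vertex a \emph{congestion}, which measures how much of the precomputed structure depends on it. Since the total congestion is bounded, few vertices exceed a threshold, and these can be treated separately. The expensive structure is then rebuilt rarely, while a cheaper one is rebuilt often.

We use an analogous notion of congestion for the steps of an interior point method. We divide the network into pieces in which Laplacian systems can be solved quickly. The pieces meet in at most $n/\lambda$ \emph{terminals}. The expensive structure is the electrical network seen from the terminals, that is, the Schur complement. The congestion of an arc is the largest share of the energy that it can receive when potentials are applied to the terminals of its piece. These congestions sum to at most $n/\lambda$.

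We cannot delete a congested arc as in~\cite{PW20}, but we can slow it down by adding $\lambda$ times its congestion to its barrier weight. The total weight stays $O(n)$, so we still need only $\Ot(\sqrt n)$ steps. Now, however, the Schur complement is nearly constant for about $\sqrt\lambda$ consecutive steps, and these steps can be taken inside the pieces.

Two difficulties arise. First, unlike an ordinary leverage score, the congestion of an arc can change by a large factor when the conductances change only slightly. We show that it is nevertheless stable in the norm that matters. Second, while the pieces work on their own, flow conservation is violated at the terminals. Repairing this moves the conductances, which moves the weights, which creates new violations. An energy identity shows that this feedback loop does not amplify.

Several ingredients are borrowed. Barrier weights that track leverage scores, the barrier $-\ln\cos$, and the use of a soft maximum to control the tracking error are due to Lee and Sidford~\cite{LS14}; see also~\cite{CLS19,BLL21}. Penalizing arcs with large electrical flow goes back to~\cite{CKM11,Mad13}. Schur complements have been used to make each step of a sequential interior point method cheaper~\cite{GLP21,DGG22}. The way we use the energy identity is a passivity argument from control theory~\cite{Wil72}.

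\section{Preliminaries}

We write $\Ot(\cdot)$ and $\Oh(\cdot)$ to hide factors $\log^{O(1)}n$ and $n^{o(1)}$, respectively, and we assume that $n$ is large. ``W.h.p.'' means with probability $1-n^{-a}$ for any desired constant $a$. A sum over all nodes can be computed in $O(D)$ rounds on a BFS tree. When a cited algorithm runs on a subgraph, it is given $n$ as an upper bound on the number of nodes, so its running time and failure probability refer to $n$.

Operations on vectors are coordinatewise, and $\circ$ is the entrywise product of matrices. For a positive vector $w$ on the arcs, let $\langle v,v'\rangle_w=\sum_e w_ev_ev'_e$ and $\|v\|_w^2=\langle v,v\rangle_w$. A further subscript $K$ restricts a norm or inner product to the arcs of a subgraph $K$. For a positive semidefinite matrix $H$, let $\|\zeta\|_H^2=\zeta^\top H\zeta$, and let $H^+$ be its pseudoinverse.

Let $A$ be the arc-node incidence matrix. Thus $(Ay)_e$ is the potential $y$ at the head of $e$ minus that at its tail, and a flow $x$ meets the demands if $A^\top x=b$. For conductances $c>0$, the \emph{energy} of $y$ is $\sum_ec_e(Ay)_e^2=y^\top\Lap y$, where $\Lap$ is the Laplacian. For $X\subseteq V$, the \emph{harmonic extension} $\hat\zeta$ of $\zeta\in\mathbb R^X$ is its extension to $V$ of minimum energy. This energy equals $\|\zeta\|_H^2$, where $H$ is the \emph{Schur complement} of $\Lap$ onto $X$. If $r\in\mathbb R^X$ sums to zero and is padded with zeros, then $\Lap^+r$ is the harmonic extension of $H^+r$, up to an additive constant.

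We use three black boxes. In the HYBRID model, the nodes are numbered consecutively. In each round they may use their links as in CONGEST, and in addition each node may send and receive $O(\log n)$ messages to and from arbitrary nodes.

\begin{lemma}[\cite{FGL21,ALH22}]\label{lem:solver}
Consider a connected network with conductances between $n^{-O(1)}$ and $n^{O(1)}$. For any constant $a$, a system in its Laplacian can be solved w.h.p., to relative error $n^{-a}$ in the energy norm, in $\Oh(\sqrt n+D)$ CONGEST rounds, and also in $n^{o(1)}$ HYBRID rounds.
\end{lemma}

A \emph{$\phi$-expander} is a graph of conductance at least $\phi$. It has diameter $\Ot(1/\phi)$ and mixing time $\Ot(1/\phi^2)$.

\begin{lemma}[\cite{CMPS25}]\label{lem:decomp}
In $\Ot(1/\phi^4)$ CONGEST rounds, the nodes can w.h.p.\ be partitioned into sets that induce $\phi$-expanders, such that only an $\Ot(\phi)$ fraction of the links joins different sets.
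\end{lemma}

\begin{lemma}[\cite{GKS17}, see also \cite{GL18}]\label{lem:routing}
Suppose that each node of a $\phi$-expander is the source and the destination of $\Ot(1)$ messages, addressed by identifier. Then all messages can be delivered w.h.p.\ in $\Oh(1/\phi^2)$ CONGEST rounds.
\end{lemma}

\section{The Framework}

This section describes the interior point method and bounds its numbers of global and local steps. Section~\ref{sec:impl} implements the steps. We begin with two preprocessing lemmas. The first is proved in Section~\ref{sec:division}.

\begin{lemma}\label{lem:division}
Let $1\le\lambda\le n$. In $\Oh(\lambda^4+D)$ rounds, we can w.h.p.\ add virtual links to $G$, partition all links into connected subgraphs called \emph{pieces}, and choose a nonempty set $X$ of \emph{terminals} containing every node that lies in two pieces, such that:
\begin{enumerate}
\item $\sum_K|V(K)\cap X|\le n/\lambda$, where the sum is over all pieces $K$;
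\item one round on the enlarged network can be simulated in $n^{o(1)}$ rounds; and
\item one HYBRID round can be simulated in all pieces at once in $\Oh(\lambda^2)$ rounds.
\end{enumerate}
\end{lemma}

An arc belongs to the piece of its link. The second lemma combines standard tricks (cf.~\cite{DS08}) and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:normal}
At a cost of $\Oh(D)$ rounds, we may assume the following w.h.p. Every link of the enlarged network carries an arc, and the number of arcs is $m\ge n$. The flow $u/2$ meets the demands. The optimal flow $x^*$ is unique and integral. With $U=\|u\|_\infty$, every feasible flow $x$ with $q^\top x\le q^\top x^*+1/(4U)$ satisfies $\|x-x^*\|_\infty\le1/4$. Finally, $U$ and $\|q\|_\infty$ lie between $1$ and $n^{O(1)}$.
\end{lemma}

\subsection{Congestion}

Fix conductances $c>0$. Let $P_0$ be the orthogonal projection onto the vectors $\sqrt c\,(Ay)$ with $y_X=0$. Let $P$ be the orthogonal projection onto the vectors that agree on each piece with some $\sqrt c\,(Ay)$, where $y$ may depend on the piece. Both matrices are block diagonal with one block per piece, and $Q=P-P_0$ is also an orthogonal projection. Define
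\[
\sigma_e=(P_0)_{ee},\qquad \chi_e=Q_{ee},\qquad \tau_e(c)=\frac nm+\sigma_e+\lambda\chi_e .
\]
We call $\chi_e$ the \emph{congestion} of $e$, and $\tau_e$ its \emph{target weight}. For every $\zeta\in\mathbb R^X$, the vector $j=\sqrt c\,(A\hat\zeta)$ lies in the range of $P$ and is orthogonal to the range of $P_0$. So $Qj=j$, and therefore
\begin{equation}\label{eq:cong}
j_e^2\le\chi_e\|j\|_2^2=\chi_e\|\zeta\|_H^2 .
\end{equation}

The next lemma bounds the total congestion, shows that the Schur complement moves $\sqrt\lambda$ times more slowly than the conductances, and controls the movement of the target weights. The constant $1$ in its third item is essential.

\begin{lemma}\label{lem:cong}
We have $\sum_e\chi_e\le n/\lambda$ and $\sum_e\tau_e\le3n$. If $c$ changes over time at rate $v=\frac{d}{ds}\ln c$, then:
\begin{enumerate}
\item $|\zeta^\top\dot H\zeta|\le\lambda^{-1/2}\|v\|_\tau\,\|\zeta\|_H^2$ for all $\zeta\in\mathbb R^X$;
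\item for each arc $e$ of a piece $K$, $|\dot\tau_e/\tau_e-\iota_ev_e|\le2\|v\|_{\tau,K}$, where $\iota_e=1-n/(m\tau_e)\in[0,1]$; and
\item $\|\dot\tau/\tau\|_\tau\le\|v\|_\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
The rank of $P_0$ is $n-|X|$, and the rank of $P$ is at most $\sum_K|V(K)|\le n-|X|+n/\lambda$. The trace of a projection is its rank, which gives both sums.

For item 1, since $\hat\zeta$ minimizes the energy, $\zeta^\top\dot H\zeta=\sum_ev_ej_e^2$. By Cauchy--Schwarz and \eqref{eq:cong}, this has absolute value at most $\|j\|_2^2(\sum_e\chi_ev_e^2)^{1/2}$, and $\chi_e\le\tau_e/\lambda$.

Both $P_0$ and $P$ have the form $\Pi=C^{1/2}B(B^\top CB)^{-1}B^\top C^{1/2}$ with $C=\Diag(c)$ and a fixed matrix $B$. Differentiating gives $\dot\Pi_{ee}=\Pi_{ee}v_e-\sum_f\Pi_{ef}^2v_f$. Hence $\dot\tau=Mv$ for the symmetric matrix
\[
M=\big(\Diag(\sigma)-P_0\circ P_0\big)+\lambda\big(\Diag(\chi)-Q\circ Q-2\,Q\circ P_0\big).
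\]
For item 2, let $\Pi,\Pi'\in\{P_0,Q\}$. From $\sum_f(\Pi'_{ef})^2=\Pi'_{ee}$ and $\Pi_{ef}^2\le\Pi_{ee}\Pi_{ff}$ we get
\[
\Big|\sum_f\Pi'_{ef}\Pi_{ef}v_f\Big|\le\sqrt{\Pi'_{ee}\Pi_{ee}}\;\Big(\sum_{f\in K}\Pi_{ff}v_f^2\Big)^{1/2}.
\]
The last factor is at most $\|v\|_{\tau,K}$ for $\Pi=P_0$, and at most $\|v\|_{\tau,K}/\sqrt\lambda$ for $\Pi=Q$. So the three entrywise products contribute at most $(\sigma_e+\sqrt\lambda\chi_e+2\sqrt{\sigma_e\lambda\chi_e})\|v\|_{\tau,K}\le2\tau_e\|v\|_{\tau,K}$ to $|\dot\tau_e|$. The two diagonal matrices contribute exactly $\iota_e\tau_ev_e$.

For item 3, the Schur product theorem gives $0\preceq\Pi\circ\Pi'\preceq\Pi\circ I$ for any two orthogonal projections. Thus $0\preceq P_0\circ P_0\preceq\Diag(\sigma)$ and
\[
0\preceq Q\circ Q+2\,Q\circ P_0\preceq2\,Q\circ P\preceq2\Diag(\chi).
\]
It follows that $-\Diag(\tau)\preceq M\preceq\Diag(\tau)$, which implies the claim.
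\end{proof}

\subsection{Following the Central Path}

Let $L=C_0\ln n$, where the constant $C_0$ is large in terms of the exponents in Lemma~\ref{lem:normal}. We assume $L^{14}\le\lambda\le n$ and set
\[
\beta=\frac1{10L},\qquad\kappa=L^4,\qquad R=\frac{\sqrt\lambda}{L^3},\qquad\ell=\frac{\sqrt\lambda}{L^7},\qquad J=\lceil L^2\sqrt\lambda\,\rceil .
\]

\paragraph{The state.} The state consists of barrier weights $w>0$ on the arcs, terminal potentials $y_X$, and a cost multiplier $t\ge0$. Let $k_e=\pi/u_e$. Potentials $y$ on all nodes determine
\begin{equation}\label{eq:law}
g=Ay-tq,\qquad\tan\alpha_e=\frac{g_e}{w_ek_e},\qquad x_e=\frac{u_e}2+\frac{\alpha_e}{k_e},\qquad c_e=\frac{\partial x_e}{\partial g_e}=\frac{\cos^2\alpha_e}{w_ek_e^2},
\end{equation}
where $|\alpha_e|<\pi/2$, so that $0<x_e<u_e$. We fix the potentials outside $X$ by requiring that $x$ meets the demand of every non-terminal. Since $A^\top(u/2)=b$, this says that they minimize the strictly convex and coercive function $\sum_e\int_0^{g_e}k_e^{-1}\arctan(g'/(w_ek_e))\,dg'$. So they exist, are unique, and depend smoothly on the state. Within a piece they depend only on the state of that piece.

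The \emph{imbalance} is $r=(A^\top x-b)_X$, and its entries sum to zero. If $r=0$, then $x$ minimizes $tq^\top x-\sum_ew_e\ln\cos\alpha_e$ over all feasible flows, so it lies on a weighted central path.

\paragraph{The schedule.} The state evolves in a continuous time $s\in[-L,\send]$. Let $t_0=1/(mU\|q\|_\infty)$ and $t=t_0\max(0,e^s-1)$. Let $\send\le L$ be the time at which $t=24nU$. We measure congestion with respect to the modified conductances
\[
\tilde c=c^{\theta},\qquad\theta=(1-\beta)\min(1,\,1+s/L).
\]
Negative times serve only to initialize the weights, starting from $\tilde c=1$. From now on, $\chi$, $\tau$, $H$, $\Lap$ and harmonic extensions refer to $\tilde c$. Put
\[
z=\ln(w/\tau),\qquad\|r\|_*=\|r\|_{H^+},\qquad\psi=\exp(\|r\|_*^2/R^2),\qquad\xi^*=-\psi H^+r .
\]

\paragraph{The algorithm.} We steer the state by two piecewise constant \emph{controls}, $\omega$ on the arcs and $\xi$ on the terminals:
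\begin{equation}\label{eq:dyn}
\tfrac{d}{ds}\ln w=\omega,\qquad\dot y_X=y_X+\xi .
\end{equation}
Ideally $\omega=-\sinh(\kappa z)$, which pulls the weights towards their targets, and $\xi=\xi^*$, which reduces the imbalance. Algorithm~\ref{alg} refreshes $\omega$ in every \emph{local step}. It refreshes $\xi$, which needs the whole network, only once per \emph{period}.

\begin{algorithm}[ht]
\caption{\textsc{MinCostFlow}}\label{alg}
\DontPrintSemicolon
$s_0\gets-L$; $y_X\gets0$; $w\gets$ an estimate of $\tau$ for $\tilde c=1$\;
\While{$s_0<\send$}{
Compute estimates $\xi$ of $\xi^*$ and $\Xi$ of $\|\xi\|_H$ at time $s_0$\;
Let the \emph{horizon} be $0$ if $s_0<0$, and $\send$ otherwise\;
\ForEach{piece $K$ in parallel, with its own clock starting at $s_0$}{
\For{$J$ local steps, stopping at the horizon}{
Compute an estimate $\tilde z_e$ of $z_e$ for each arc $e$ of $K$\;
$\omega_e\gets-\sinh(\kappa\tilde z_e)$ for each arc $e$ of $K$; $\mu_K\gets\|\omega\|_{w,K}$\;
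Follow \eqref{eq:dyn} in $K$ for time $\Delta=L^{-7}/(\mu_K+\|\omega\|_{\infty,K}+\Xi+\sqrt n)$\;
}}
Find a nearly maximal admissible time $s_1$ by bisection\;
Roll all pieces back to time $s_1$, and set $s_0\gets s_1$\;
}
\Return $\hat x=x-\tilde c\,(A\Lap^+r)$, rounded to the nearest integers\;
\end{algorithm}

The \emph{recorded speed} at time $s$ is $\tilde\nu=(\sum_K\mu_K^2+\Xi^2+n)^{1/2}$, where $\mu_K$ is taken from the step of $K$ that covers $s$. A time $s$ is \emph{admissible} for the current period if all clocks reach $s$ and
\[
\int_{s_0}^s\tilde\nu^2\le\ell\sqrt n .
\]
We call $s_1$ \emph{nearly maximal} if it is the horizon or if this integral is at least $\ell\sqrt n/2$. Whatever a piece computes beyond $s_1$ is discarded.

In this section we assume that the estimates made at admissible times satisfy
\begin{equation}\label{eq:acc}
|\tilde z_e-z_e|\le L^{-7},\qquad\|\xi-\xi^*\|_H\le1,\qquad\big|\,\Xi-\|\xi\|_H\big|\le1,
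\end{equation}
and that initially $|z_e|\le L^{-7}$. Before time $0$ we have $t=0$, $y=0$, $\alpha=0$ and $r=0$, and we use $\xi=0$. We will show that the following invariant holds at all admissible times.

\begin{invariant}\label{inv}
For all arcs $e$, we have $\kappa|z_e|\le L$ and $|\ln c_e|\le L$. Moreover, $\|r\|_*^2\le LR^2$.
\end{invariant}

The invariant implies $w=(1\pm2L^{-3})\tau$, hence $w_e\ge n/(2m)$ and $\sum_ew_e\le4n$. For $s\ge0$ it also implies $e^{-0.1}\le\tilde c/c\le e^{0.1}$.

\subsection{Maintaining the Invariant}

Define the \emph{speed}, and the speed of a piece $K$, by
\[
\nu=\big(\|\omega\|_w^2+\|\xi\|_H^2+n\big)^{1/2},\qquad\nu_K=\|\omega\|_{w,K}+\|\xi\|_H+\sqrt n=O(\nu).
\]
For potentials $y'$, write $\partial y'=\sqrt{c/w}\,(Ay')$, so that $\|\partial y'\|_w^2$ is their energy under $c$. Let
\[
\eta=\dot y-y,\qquad h=\partial\eta,\qquad a=\sin\alpha,\qquad\rho=\dot\alpha/\cos\alpha,\qquad d=\tfrac{d}{ds}\ln c,\qquad v=\tfrac{d}{ds}\ln\tilde c .
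\]
Note that $\eta_X=\xi$. We have $\dot g=g+A\eta-(\dot t-t)q$ and $\sqrt{c/w}\,g=a$. Differentiating \eqref{eq:law} therefore gives
\begin{equation}\label{eq:rates}
\rho=h-a\omega+f,\qquad d=-2a\rho-\omega,\qquad\dot x=\sqrt{cw}\,\rho,
\end{equation}
where $f=a-(\dot t-t)\sqrt{c/w}\,q$. Under the invariant, $\|f\|_\infty\le2$, because $0\le\dot t-t\le t_0$ and $\sqrt{c_e/w_e}\le1/(w_ek_e)\le mU$. Also $\|v-\theta d\|_\infty\le1$, because $|\dot\theta|\le1/L$. Since the demands of the non-terminals are always met, all potentials $y'$ satisfy
\begin{equation}\label{eq:pair}
\langle\partial y',\rho\rangle_w=y'^\top A^\top\dot x=(y'_X)^\top\dot r .
\end{equation}
Finally, for $s\ge0$ and an arc $e$ of a piece $K$,
\begin{equation}\label{eq:lev}
|(\partial y')_e|\le2\|\partial y'\|_{w,K}.
\end{equation}
Indeed, under $\tilde c$ the arc $e$ receives at most a fraction $P_{ee}\le\tau_e$ of the energy of $y'$ in $K$. Under $c$ it thus receives at most a fraction $e^{0.2}\tau_e\le2w_e$.

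The third item of the next lemma is the energy identity. It says that the conductances move no faster than the weights, apart from a term $\xi^\top\dot r$ and a small forcing term.

\begin{lemma}\label{lem:rates}
While Invariant~\ref{inv} holds:
\begin{enumerate}
\item The norms $\|\cdot\|_w$ of $h,\rho,d,v$ are $O(\nu)$, and their norms $\|\cdot\|_{w,K}$ are $O(\nu_K)$. Also $\|\dot r\|_*=O(\nu)$.
\item For each arc $e$ of a piece $K$, we have $|d_e|\le|\omega_e|+O(\nu_K)$, and $\dot z_e=(1-\vartheta_e)\omega_e\pm O(\nu_K)$ for some $\vartheta_e$ with $|\vartheta_e|\le1-\beta$.
\item The quantity $\mathcal E=\|d\|_w^2+4\|\rho\cos\alpha\|_w^2$ satisfies
\[
\mathcal E=\|\omega\|_w^2+4\,\xi^\top\dot r\pm O(\sqrt n\,\nu)\qquad\text{and}\qquad\nu^2=O(\|\omega\|_w^2+\mathcal E+n).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $s<0$, the vectors $h,f,\rho,\xi,\dot r$ all vanish and $d=-\omega$. So the steps below that use \eqref{eq:lev} or compare $c$ with $\tilde c$ are only needed for $s\ge0$.

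For item 1, let $j=\partial\hat\xi$, so $\|j\|_w\le2\|\xi\|_H$. The potentials $\eta-\hat\xi$ vanish on $X$, and they still do if we set them to zero outside $K$. By \eqref{eq:pair}, $\langle h-j,\rho\rangle_{w,K}=0$. Since $\rho=(h-j)+(j-a\omega+f)$, this gives $\|h-j\|_{w,K}\le\|j-a\omega+f\|_{w,K}$. The same holds without the subscript $K$. The bounds on $h,\rho,d,v$ now follow from \eqref{eq:rates}. For any $\zeta\in\mathbb R^X$, \eqref{eq:pair} gives $\zeta^\top\dot r=\langle\partial\hat\zeta,\rho\rangle_w\le2\|\zeta\|_H\|\rho\|_w$. Hence $\|\dot r\|_*\le2\|\rho\|_w$.

For item 2, we have $|h_e|=O(\nu_K)$ by \eqref{eq:lev}, so $d_e=(2a_e^2-1)\omega_e\pm O(\nu_K)$. By Lemma~\ref{lem:cong}(2), $\dot\tau_e/\tau_e=\iota_e\theta(2a_e^2-1)\omega_e\pm O(\nu_K)$. Take $\vartheta_e=\iota_e\theta(2a_e^2-1)$.

For item 3, expand $d=-2a\rho-\omega$ and use $a^2+\cos^2\alpha=1$:
\[
\mathcal E=\|\omega\|_w^2+4\langle\rho,\rho+a\omega\rangle_w=\|\omega\|_w^2+4\langle\rho,h\rangle_w+4\langle\rho,f\rangle_w .
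\]
Here $\langle\rho,h\rangle_w=\xi^\top\dot r$ by \eqref{eq:pair}, and $|\langle\rho,f\rangle_w|=O(\sqrt n\,\nu)$. For the last claim, $2a\rho=-(d+\omega)$ gives
\[
\|\rho\|_w^2=\|a\rho\|_w^2+\|\rho\cos\alpha\|_w^2\le\tfrac12(\mathcal E+\|\omega\|_w^2).
\]
Since $\eta$ extends $\xi$, we also have $\|\xi\|_H\le2\|h\|_w\le2(\|\rho\|_w+\|\omega\|_w+\|f\|_w)$.
\end{proof}

Next we show that the controls stay close to their ideal values, although they are refreshed lazily. The bound for $\xi$ is where the congestion weights pay off.

\begin{lemma}\label{lem:period}
Let $s$ be an admissible time of a period that starts at $s_0$, and suppose that Invariant~\ref{inv} holds on $[s_0,s]$. Then on this interval:
\begin{enumerate}
\item $\nu=\Theta(\tilde\nu)$ and $\|\xi-\xi^*\|_H=O(\nu/L^3)$;
\item during one local step, $\ln c_e$ and $z_e$ change by $O(L^{-7})$, and $|\omega_e+\sinh(\kappa z_e)|=O(L^{-3})(1+|\omega_e|)$; and
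\item every piece completes fewer than $J$ local steps.
\end{enumerate}
\end{lemma}
\begin{proof}
A subscript $0$ refers to time $s_0$. In one local step, $\ln w_e$ changes by at most $L^{-7}$. So as long as $H$ is within a factor $2$ of $H_0$, we have $\nu=\Theta(\tilde\nu)$ and
\[
\int_{s_0}^s\nu\le\int_{s_0}^s\nu^2/\sqrt n=O(\ell).
\]
Lemmas~\ref{lem:cong}(1) and~\ref{lem:rates}(1) then give $H=(1\pm O(\ell/\sqrt\lambda))H_0=(1\pm O(L^{-7}))H_0$. In particular, the factor $2$ is never reached.

By Lemma~\ref{lem:rates}(1), $\|r-r_0\|_{H_0^+}=O(\ell)$. Let $\varrho=\|r_0\|_{H_0^+}$, which is at most $R\sqrt L\le\sqrt\lambda$. Then
\[
\|H^+r-H_0^+r_0\|_{H_0}=O(\ell+L^{-7}\varrho)=O(\ell)\qquad\text{and}\qquad\|r\|_*=\varrho\pm O(\ell).
\]
Hence $\ln\psi$ changes by $O(\sqrt L\,\ell/R)=O(L^{-3})$, and so
\[
\|\xi^*-\xi_0^*\|_{H_0}=O(L^{-3}\psi_0\varrho+\psi_0\ell).
\]
We have $\psi_0\varrho=\|\xi^*_0\|_{H_0}=O(\nu)$ by \eqref{eq:acc}. Moreover, $\psi_0\ell=L^{-4}\psi_0R\le L^{-4}(\psi_0\varrho+3R)$, because either $R\le\varrho$ or $\psi_0\le3$. As $R\le\sqrt n\le\nu$, item 1 follows.

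Throughout a local step of $K$, we have
\begin{equation}\label{eq:step}
\Delta\cdot(\nu_K+\|\omega\|_{\infty,K})=\Theta(L^{-7}).
\end{equation}
By Lemma~\ref{lem:rates}(2), $\ln c_e$ and $z_e$ thus change by $O(L^{-7})$. So $\kappa z_e$ stays within $O(L^{-3})$ of $\kappa\tilde z_e$, which gives item 2.

For item 3, consider the Lipschitz function $Z=\|z\|_{\infty,K}$. By item 2, an arc $e$ that attains this maximum satisfies $\operatorname{sign}(z_e)\,\omega_e\le-\frac12\|\omega\|_{\infty,K}+1$. By Lemma~\ref{lem:rates}(2), almost everywhere
\[
\dot Z\le-\tfrac\beta2\|\omega\|_{\infty,K}+O(\nu_K).
\]
Since $0\le Z\le1$ and $\ell\ge1$, integration gives $\int_{s_0}^s\|\omega\|_{\infty,K}=O(\ell L)$. Also $\int_{s_0}^s\nu_K=O(\ell)$. By \eqref{eq:step}, the number of completed steps is $O(\ell L^8)=O(L\sqrt\lambda)<J$.
\end{proof}

We measure the error in the weights and the imbalance by the two potentials
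\[
\Phi=\frac1\kappa\sum_ew_e\cosh(\kappa z_e),\qquad\Psi=R^2\psi .
\]
Either of them may grow quickly, but only at the expense of the other.

\begin{lemma}\label{lem:potential}
Under the assumptions of Lemma~\ref{lem:period}, $\dot\Phi+\dot\Psi\le-\Omega(\nu^2/L)+O(nL)$ almost everywhere.
\end{lemma}
\begin{proof}
We have
\[
\dot\Phi=\big\langle\sinh(\kappa z),\,\omega-\dot\tau/\tau\big\rangle_w+\tfrac1\kappa\big\langle\omega,\cosh(\kappa z)\big\rangle_w .
\]
By Lemma~\ref{lem:period}(2), $\|\sinh(\kappa z)+\omega\|_w=O(\nu/L^3)$. In particular, the last term is $O(\nu^2/L^4)$. By Lemma~\ref{lem:cong}(3) and $w=(1\pm2L^{-3})\tau$,
\[
\|\dot\tau/\tau\|_w\le(1+O(L^{-3}))\|v\|_w\le(1-\beta)\|d\|_w+O(\sqrt n+\nu/L^3).
\]
Write $\mathrm{err}$ for any term of size $O(\nu^2/L^2+\sqrt n\,\nu)$. Using $2\|\omega\|_w\|d\|_w\le\|\omega\|_w^2+\mathcal E$ and then Lemma~\ref{lem:rates}(3),
\begin{align*}
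\dot\Phi&\le-\|\omega\|_w^2+\tfrac{1-\beta}2\big(\|\omega\|_w^2+\mathcal E\big)+\mathrm{err}\\
&=\tfrac12\big(\mathcal E-\|\omega\|_w^2\big)-\tfrac\beta2\big(\|\omega\|_w^2+\mathcal E\big)+\mathrm{err}
\;=\;2\,\xi^\top\dot r-\tfrac\beta2\big(\|\omega\|_w^2+\mathcal E\big)+\mathrm{err}.
\end{align*}

The kernel of $H$ always consists of the constant vectors. So with $\zeta=H^+r$,
\[
\dot\Psi=\psi\,(2\zeta^\top\dot r-\zeta^\top\dot H\zeta)=-2\,\xi^{*\top}\dot r-\psi\,\zeta^\top\dot H\zeta .
\]
We have $\psi\|r\|_*=\|\xi^*\|_H=O(\nu)$ and $\|r\|_*\le\sqrt\lambda/L^2$. By Lemma~\ref{lem:cong}(1), the last term therefore has absolute value at most $\psi\|r\|_*^2\cdot O(\nu/\sqrt\lambda)=O(\nu^2/L^2)$. Finally, $|(\xi-\xi^*)^\top\dot r|\le\|\xi-\xi^*\|_H\|\dot r\|_*=O(\nu^2/L^3)$. Adding up,
\[
\dot\Phi+\dot\Psi\le-\tfrac\beta2\big(\|\omega\|_w^2+\mathcal E\big)+\mathrm{err}\le-\Omega(\nu^2/L)+O(n+\nu^2/L^2+\sqrt n\,\nu),
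\]
where we used Lemma~\ref{lem:rates}(3) again. The claim follows from $\sqrt n\,\nu\le\varepsilon\nu^2/L+nL/\varepsilon$ with a small constant $\varepsilon$.
\end{proof}

It remains to control the conductances and the cost. For both we use the repaired flow $\hat x=x-\tilde c\,(A\Lap^+r)$.

\begin{lemma}\label{lem:repair}
If Invariant~\ref{inv} holds at time $s$, then $\hat x$ is feasible, $t\,q^\top(\hat x-x^*)\le6n$, and $|\ln c_e|\le L/2$ for all arcs $e$.
\end{lemma}
\begin{proof}
For $s<0$ we have $\hat x=u/2$ and $c=1/(wk^2)$, and the claims are immediate. Let $s\ge0$. Clearly $A^\top\hat x=b$. Write $\hat x=u/2+\hat\alpha/k$. We apply \eqref{eq:cong} with $\zeta=H^+r$, and use $\tilde c\le2c$ and $\chi\le2w/\lambda$:
\[
|\hat\alpha_e-\alpha_e|\le k_e\sqrt{\tilde c_e\chi_e}\,\|r\|_*\le2\cos\alpha_e\cdot\|r\|_*/\sqrt\lambda\le\tfrac12\cos\alpha_e .
\]
Since $\cos\alpha_e\le\pi/2-|\alpha_e|$, the flow $\hat x$ respects the capacities.

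Any feasible flow $x'=u/2+\alpha'/k$ has $|\alpha'_e|\le\pi/2$. From $tq=Ay-g$ we get
\[
t\,q^\top(\hat x-x')=\sum_ew_e\tan\alpha_e\,(\alpha'_e-\hat\alpha_e).
\]
As $(\pi/2-|\alpha_e|)|\tan\alpha_e|\le1$, each summand is at most $\frac32w_e$. Taking $x'=x^*$ gives the cost bound. Taking $x'=u/2$ gives
\[
\sum_ew_e\alpha_e\tan\alpha_e\le tU\|q\|_1+2n .
\]
All summands on the left are nonnegative, $w_e\ge n/(2m)$, and $t\le24nU$. Thus $|\tan\alpha_e|\le n^{O(1)}$, with an exponent that does not depend on $C_0$. Since $1/c_e=w_ek_e^2(1+\tan^2\alpha_e)$, the last claim holds when $C_0$ is large enough.
\end{proof}

\begin{corollary}\label{cor:framework}
Invariant~\ref{inv} holds at all admissible times, and each period has a nearly maximal admissible time. Algorithm~\ref{alg} returns $x^*$ after $\Ot(\sqrt{n/\lambda})$ periods.
\end{corollary}
\begin{proof}
Initially all three inequalities of the invariant are strict, and $\Phi+\Psi\le2n$. Suppose that the invariant holds up to an admissible time $s$. The whole time span has length at most $2L$, so Lemma~\ref{lem:potential} gives
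\[
\Phi(s)+\Psi(s)=O(nL^2)\qquad\text{and}\qquad\int_{-L}^s\nu^2=O(nL^3).
\]
Since $w_e\ge n/(2m)$ and $R\ge1$, both $\cosh(\kappa z_e)$ and $\psi$ are at most $e^{L/2}$. Together with Lemma~\ref{lem:repair}, this shows that all three inequalities are still strict at time $s$. By continuity, the invariant never fails.

By Lemma~\ref{lem:period}(3), no piece runs out of steps at an admissible time. So the last admissible time of a period is the horizon, or else it exhausts the budget $\ell\sqrt n$. Every period except the two that end at a horizon contributes $\Omega(\ell\sqrt n)$ to $\int\nu^2$. Hence there are $O(\sqrt nL^3/\ell)=\Ot(\sqrt{n/\lambda})$ periods.

At time $\send$, Lemma~\ref{lem:repair} gives $q^\top(\hat x-x^*)\le1/(4U)$. By Lemma~\ref{lem:normal}, $\|\hat x-x^*\|_\infty\le1/4$.
\end{proof}

\section{An Efficient Distributed Algorithm}\label{sec:impl}

We now construct the pieces, implement the steps of Algorithm~\ref{alg}, and choose $\lambda$.

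\subsection{Dividing the Network}\label{sec:division}

Applied directly to $G$, Lemma~\ref{lem:decomp} cuts a fraction of the links. In a dense network this could make every node a terminal. We therefore decompose a sparse virtual network instead.

\begin{proof}[Proof of Lemma~\ref{lem:division}]
Apply Lemma~\ref{lem:decomp} with $\phi=1/\log^{O(1)}n$, so that at most half of the links are cut, and repeat on the cut links. After $O(\log n)$ repetitions, $E$ is partitioned into \emph{clusters}. Each cluster is a $1/\log^{O(1)}n$-expander, and each node lies in $O(\log n)$ clusters. Number the nodes of each cluster along a BFS tree of the cluster. The clusters share no links, so by Lemma~\ref{lem:routing} they can all simulate a HYBRID round in $n^{o(1)}$ rounds.

On the nodes of each cluster, place a fixed graph with constant degree and constant edge expansion. Let $\Gamma$ be the union of these graphs. It has $O(n\log n)$ edges, and one round on $\Gamma$ can be simulated in $n^{o(1)}$ rounds. Apply Lemma~\ref{lem:decomp} to $\Gamma$ with $\phi=1/(\lambda\log^{C_1}n)$, for a large constant $C_1$. This takes $\Oh(\lambda^4)$ rounds. It partitions $V$ into \emph{parts} and cuts $\Ot(\phi n)$ edges of $\Gamma$. The edges of $\Gamma$ inside the parts are our virtual links, which proves item 2.

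If a part contains more than half of the nodes of a cluster, we \emph{assign} the cluster to that part, and we call its other nodes its \emph{strays}. If there is no such part, all nodes of the cluster are strays. A cluster decides this with $O(\log n)$ counting operations, since the label of a majority part is the median label. By edge expansion, the number of strays of a cluster is at most a constant times the number of cut edges in its constant-degree graph. An edge of $\Gamma$ belongs to $O(\log n)$ of these graphs. So there are $\Ot(\phi n)$ strays in total, counted once per cluster.

Each unassigned cluster is a piece. Each part $Y$ with at least two nodes gives a piece that consists of $\Gamma[Y]$ and all clusters assigned to $Y$. (No cluster is assigned to a singleton part.) These pieces are connected, and they partition the links. Let $X$ be the set of nodes that lie in more than one piece, or one arbitrary node if there is only one piece. A node that is a stray of $i$ clusters lies in at most $i+1$ pieces. So the sum in item 1 is at most twice the number of strays, or it equals $1$. This proves item 1 for large $C_1$.

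For item 3, we have already dealt with unassigned clusters, so consider the piece of a part $Y$. Within each cluster assigned to $Y$, match the strays to distinct nodes of $Y$, their \emph{proxies}. A stray of several such clusters uses one of them. A stray and its proxy communicate through their cluster, and each node is the proxy of $O(\log n)$ strays. Using a BFS tree of $\Gamma[Y]$, number the nodes of $Y$ first and the strays after them. The proxy of the stray with number $i$ registers at the node of $Y$ whose number is congruent to $i$ modulo $|Y|$. That node forwards all messages addressed to $i$, and it serves $O(\log n)$ strays. A HYBRID round thus reduces to $O(1)$ applications of Lemma~\ref{lem:routing} in $\Gamma[Y]$, which take $\Oh(1/\phi^2)=\Oh(\lambda^2)$ rounds.
\end{proof}

\subsection{Implementing the Steps}

The state is defined exactly by the initial weights, the controls and the step lengths, all of which we round to $O(\log n)$ bits. It is never overwritten by a numerical solution. Numerical errors thus affect only the estimates in \eqref{eq:acc} and the final output, and they do not accumulate.

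We normalize $y$ and $\xi$ to be zero at a fixed terminal. Under Invariant~\ref{inv}, all relevant numbers are then polynomially bounded, as are the reciprocals of all weights and conductances. Below, ``accurately'' means up to error $n^{-a}$ for as large a constant $a$ as we need. Every subroutine is cut off after its allotted number of rounds, so computations beyond the last admissible time do no harm.

\begin{lemma}\label{lem:local}
All pieces can perform one local step in $\Oh(\lambda^2)$ rounds. If the invariant holds up to the start of the step and that time is admissible, then w.h.p.\ the estimates $\tilde z_e$ satisfy \eqref{eq:acc}.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:solver} and~\ref{lem:division}, a piece can compute sums and maxima, and accurately solve a system in its own Laplacian, in $\Oh(\lambda^2)$ rounds.

It can also solve a \emph{grounded} system, in which the terminal potentials are zero and the non-terminals have demands $b'$. To do so, we use a doubling trick in the spirit of~\cite{Gre96}. Take two copies of the piece with demands $b'$ and $-b'$, and join the two copies of each terminal by an edge of polynomially large conductance $M$. Solve this Laplacian system, and take half the difference between the two copies. No edge carries more than $\|b'\|_1$ units of current, so the result is at most $\|b'\|_1/M$ in absolute value at the terminals. By the maximum principle, it is within this error of the grounded solution. A harmonic extension reduces to one grounded system.

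\emph{Computing the potentials.} Before time $0$ we have $y=0$. Afterwards, suppose that we accurately know the potentials at the start $s'$ of a local step, and want them at an admissible time $s''$ within that step. Since $\dot y=y+\eta$,
\[
y(s'')=e^{s''-s'}y(s')+\int_{s'}^{s''}e^{s''-s}\eta(s)\,ds .
\]
We start from the guess $e^{s''-s'}y(s')+(e^{s''-s'}-1)\hat\xi$, with $\hat\xi$ taken at time $s'$. It agrees with $y(s'')$ on the terminals. By Lemma~\ref{lem:rates}(1), Lemma~\ref{lem:period}(2) and \eqref{eq:step}, its error has norm $\|\partial(\cdot)\|_{w,K}=O(\Delta\nu_K)=O(L^{-7})$.

By \eqref{eq:lev}, any potentials with such a small error have each $g_e$ correct up to $O(L^{-7})\sqrt{w_e/c_e}$. The quantity $\sqrt{w_e/c_e}=(w_e^2k_e^2+g_e^2)^{1/2}$ is $1$-Lipschitz in $g_e$. So all conductances between these potentials and $y(s'')$ are within a factor $1\pm O(L^{-7})$ of $c(s')$. The violation of the demands at the non-terminals equals the error multiplied by an average of the corresponding grounded Laplacians. Hence solving a grounded system with conductances $c(s')$ for this violation, and subtracting the solution, at least halves the error. After $O(\log n)$ repetitions we know $y(s'')$ accurately, and with it $x$, $c$ and $\tilde c$.

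\emph{Estimating the target weights.} We proceed as in~\cite{SS11}. For a vector $\gamma$ of independent random signs on the arcs of the piece, one ordinary and one grounded system give $P\gamma$ and $P_0\gamma$, and hence $Q\gamma$. We average $(P_0\gamma)_e^2$ and $(Q\gamma)_e^2$ over $O(L^{15})$ fresh vectors. By the Johnson--Lindenstrauss lemma~\cite{Ach03}, this gives $\sigma_e$ and $\chi_e$ within a factor $1\pm L^{-7}/4$ w.h.p. Errors of the solver are negligible because $\tau_e\ge n/m$. Errors in $\tilde c$ are negligible by Lemma~\ref{lem:cong}(2). The same procedure yields the initial weights.
\end{proof}

\begin{lemma}\label{lem:global}
A period takes $\Oh(\sqrt n+D+\lambda^{5/2})$ rounds, and w.h.p.\ its estimates $\xi$ and $\Xi$ satisfy \eqref{eq:acc}.
\end{lemma}
\begin{proof}
Each terminal computes its imbalance from its incident arcs. One Laplacian solve in the enlarged network accurately gives $\Lap^+r$ in $\Oh(\sqrt n+D)$ rounds. One global sum then gives $\|r\|_*^2=r^\top\Lap^+r$, and from it $\psi\le e^L$, $\xi$ and $\Xi$. The $J$ local steps take $\Oh(\lambda^{5/2})$ rounds.

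Admissibility is monotone in time, and it can be tested by a global sum over the recorded steps. At admissible times $\tilde\nu\le e^{O(L)}$. By Corollary~\ref{cor:framework}, $O(\log n)$ tests therefore find a nearly maximal admissible time $s_1$. Each piece recomputes its potentials at $s_1$ as in Lemma~\ref{lem:local}.
\end{proof}

The two lemmas need the invariant only up to the time of the estimate, and Corollary~\ref{cor:framework} needs only earlier estimates to extend the invariant. So they combine by induction over time, with a union bound over the polynomially many randomized calls.

\subsection{Flows and Matchings}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:framework} and Lemma~\ref{lem:global}, Algorithm~\ref{alg} runs for $\Ot(\sqrt{n/\lambda})$ periods of $\Oh(\sqrt n+D+\lambda^{5/2})$ rounds each. One more Laplacian solve gives $\hat x$ up to error $1/8$ on each arc, so rounding yields $x^*$. Together with Lemma~\ref{lem:division}, the number of rounds is
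\[
\Oh\Big(\lambda^4+\sqrt n\,\lambda^2+\sqrt{n/\lambda}\,(\sqrt n+D)\Big).
\]
For $\lambda=n^{1/5}$, this is $\Oh(n^{9/10}+Dn^{2/5})$. Maximum Flow needs $O(\log n)$ runs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
A BFS tree gives the bipartition into left and right nodes. Each node $v$ simulates a copy $v'$. The copies are joined like the BFS tree, by arcs in both directions with capacity $n$ and cost $0$. Add an arc $(v',v)$ for each left node and an arc $(v,v')$ for each right node, with capacity $1$ and cost $0$. Direct each original edge from left to right, with capacity $1$ and cost equal to minus its weight. Set all demands to zero.

The original edges used by an integral feasible flow form a matching, and every matching extends to such a flow. The new network has $2n$ nodes and diameter $O(D)$, and it can be simulated with constant overhead. Now apply Theorem~\ref{thm:main}.
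\end{proof}

\section{Conclusion}

We have shown that exact maximum flows, minimum-cost flows and bipartite matchings can be computed in a sublinear number of rounds whenever $D\le n^{3/5-\varepsilon}$. A polynomial gap to the lower bound $\tilde\Omega(\sqrt n+D)$ remains, and we do not expect the exponent $9/10$ to be optimal.

Our algorithm uses a single layer of terminals. It is natural to ask whether a hierarchy of layers, each with its own congestion weights and its own refresh rate, gives a better bound. Other open questions are whether sublinear time can be achieved deterministically, and whether it can be achieved for matchings in non-bipartite networks.

\begin{thebibliography}{CMPS25}\small
\bibitem[Ach03]{Ach03} D. Achlioptas. Database-friendly random projections: Johnson--Lindenstrauss with binary coins. \emph{JCSS}, 2003.
\bibitem[AKO18]{AKO18} M. Ahmadi, F. Kuhn, R. Oshman. Distributed approximate maximum matching in the CONGEST model. \emph{DISC}, 2018.
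\bibitem[ALH+22]{ALH22} I. Anagnostides, C. Lenzen, B. Haeupler, G. Zuzic, T. Gouleakis. Almost universally optimal distributed Laplacian solvers via low-congestion shortcuts. \emph{DISC}, 2022.
\bibitem[BLL+21]{BLL21} J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song, D. Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. \emph{STOC}, 2021.
\bibitem[CKM+11]{CKM11} P. Christiano, J. Kelner, A. M\k{a}dry, D. Spielman, S.-H. Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. \emph{STOC}, 2011.
\bibitem[CLS19]{CLS19} M. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. \emph{STOC}, 2019.
\bibitem[CMPS25]{CMPS25} D. Chen, S. Meierhans, M. Probst Gutenberg, T. Saranurak. Parallel and distributed expander decomposition: simple, fast, and near-optimal. \emph{SODA}, 2025.
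\bibitem[DGG+22]{DGG22} S. Dong, Y. Gao, G. Goranci, Y. T. Lee, R. Peng, S. Sachdeva, G. Ye. Nested dissection meets IPMs: planar min-cost flow in nearly-linear time. \emph{SODA}, 2022.
\bibitem[DHK+12]{DHK12} A. Das Sarma, S. Holzer, L. Kor, A. Korman, D. Nanongkai, G. Pandurangan, D. Peleg, R. Wattenhofer. Distributed verification and hardness of distributed approximation. \emph{SIAM J. Comput.}, 2012.
\bibitem[DS08]{DS08} S. Daitch, D. Spielman. Faster approximate lossy generalized flow via interior point algorithms. \emph{STOC}, 2008.
\bibitem[Elk17]{Elk17} M. Elkin. Distributed exact shortest paths in sublinear time. \emph{STOC}, 2017.
\bibitem[FGL+21]{FGL21} S. Forster, G. Goranci, Y. P. Liu, R. Peng, X. Sun, M. Ye. Minor sparsifiers and the distributed Laplacian paradigm. \emph{FOCS}, 2021.
\bibitem[GKK+15]{GKK15} M. Ghaffari, A. Karrenbauer, F. Kuhn, C. Lenzen, B. Patt-Shamir. Near-optimal distributed maximum flow. \emph{PODC}, 2015.
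\bibitem[GKS17]{GKS17} M. Ghaffari, F. Kuhn, H.-H. Su. Distributed MST and routing in almost mixing time. \emph{PODC}, 2017.
\bibitem[GL18]{GL18} M. Ghaffari, J. Li. New distributed algorithms in almost mixing time via transformations from parallel algorithms. \emph{DISC}, 2018.
\bibitem[GLP21]{GLP21} Y. Gao, Y. P. Liu, R. Peng. Fully dynamic electrical flows: sparse maxflow faster than Goldberg--Rao. \emph{FOCS}, 2021.
\bibitem[Gre96]{Gre96} K. Gremban. \emph{Combinatorial preconditioners for sparse, symmetric, diagonally dominant linear systems}. PhD thesis, Carnegie Mellon University, 1996.
\bibitem[IKY24]{IKY24} T. Izumi, N. Kitamura, Y. Yamaguchi. A nearly linear-time distributed algorithm for exact maximum matching. \emph{SODA}, 2024.
\bibitem[LS14]{LS14} Y. T. Lee, A. Sidford. Path finding methods for linear programming. \emph{FOCS}, 2014.
\bibitem[Mad13]{Mad13} A. M\k{a}dry. Navigating central path with electrical flows: from flows to matchings, and back. \emph{FOCS}, 2013.
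\bibitem[PW20]{PW20} M. Probst Gutenberg, C. Wulff-Nilsen. Fully-dynamic all-pairs shortest paths: improved worst-case time and space bounds. \emph{SODA}, 2020.
\bibitem[Sen26]{Sen26} S. Senge. Exact shortest paths and maximum flow in planar networks in the CONGEST model. arXiv:2611.02256, 2026.
\bibitem[SS11]{SS11} D. Spielman, N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 2011.
\bibitem[Vos23]{Vos23} T. de Vos. Minimum cost flow in the CONGEST model. \emph{SIROCCO}, 2023.
\bibitem[Wil72]{Wil72} J. C. Willems. Dissipative dynamical systems, part I: general theory. \emph{Arch. Rational Mech. Anal.}, 1972.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:normal}}\label{app}

If the demands do not sum to zero, we report infeasibility. Otherwise, add two opposite \emph{auxiliary} arcs on every link of the enlarged network, each with capacity $2$ and cost $n\|q\|_\infty+1$. Now $m\ge2(n-1)\ge n$. The vector $b-A^\top(u/2)$ is half-integral and sums to zero, so we can route it along a BFS tree of $G$ by computing subtree sums. If a tree link must carry $\varphi$ units in some direction, raise the capacity of its auxiliary arc in that direction by the integer $2\varphi$. Then $u/2$ meets the demands.

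Suppose that the original instance has a feasible flow $x'$, and that an optimal flow $x$ of the new instance uses an auxiliary arc. Decompose $x'-x$ into simple cycles that agree with it in sign. None of them increases the flow on an auxiliary arc, and one of them decreases it. That cycle has negative cost, a contradiction. So the original instance is feasible exactly if an optimal flow of the new instance avoids all auxiliary arcs, and in that case this flow is optimal for the original instance. The condition can be checked in $\Oh(D)$ rounds.

Next, let $M=n^amU$ for a large integer constant $a$. Replace each cost $q_e$ by $M^2q_e+p_e$, where the $p_e$ are independent and uniform in $\{1,\dots,M\}$. The vertices of the flow polytope are integral. The perturbation changes the cost difference between two of them by at most $mUM<M^2$, so every new optimum is an old optimum.

Fix all costs but that of $e$. As a function of this cost, the optimal value is concave and piecewise linear with integer slopes in $[0,U]$, so it has at most $U$ breakpoints. If two optimal vertices differ on $e$, then the cost of $e$ is a breakpoint. By a union bound, the optimum $x^*$ is unique with probability at least $1-mU/M=1-n^{-a}$.

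Finally, write a feasible flow $x$ as a convex combination of vertices. Every vertex other than $x^*$ costs at least $1$ more than $x^*$. If $q^\top x\le q^\top x^*+1/(4U)$, these vertices thus have total coefficient at most $1/(4U)$, and so $\|x-x^*\|_\infty\le1/4$. \qed

\end{document}
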